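# The Core Ingram Conjecture is false: almost all tent map cores have homeomorphic inverse limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Core Ingram Conjecture asserts that the cores of tent maps with different slopes have non-homeomorphic inverse limits. We disprove it. One homeomorphism class, which we describe exactly, contains a residual set of slopes of full Lebesgue measure in $(\sqrt2,2]$. We also prove that if the map is Fibonacci-like or long-branched, then its core inverse limit determines the slope among all slopes.

## 1. Introduction

For $s\in(\sqrt2,2]$ let $T(x)=T_s(x)=1-s|x|$. This map is affinely conjugate to $\min\{sx,s(1-x)\}$. Put $c_n=T^n(0)$. The *core* is $I=I_s=[c_2,c_1]=[1-s,1]$, and its inverse limit is
$$X_s=\{(x_0,x_1,\dots): x_k\in I,\ T(x_{k+1})=x_k\}.$$
We use the projections $\pi_k(x)=x_k$ and the metric $\sum_k2^{-k}|x_k-y_k|$.

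### Previous results

Barge, Bruin and Štimac [BBS] proved Ingram's conjecture: the inverse limits of the unrestricted tent maps are pairwise non-homeomorphic. Their proof uses a ray outside the core. The **Core Ingram Conjecture** states that $X_s\cong X_t$ implies $s=t$. For slopes $1<s\le\sqrt2$ the core inverse limit consists of two copies of an unrestricted one [BBS, Lemma 2.1], so the problem concerns $(\sqrt2,2]$.

The conjecture has been proved in the following cases:

- both critical orbits are periodic (Kailhofer [K]) or finite (Štimac [Š]);
- both maps are Fibonacci-like (Bruin and Štimac [BŠ1]);
- both critical points are non-recurrent (Anušić, Bruin and Činč [ABČ]).

To my knowledge the general case has remained open. Barge, Brucks and Diamond [BBD] showed that, for a residual set of slopes, $X_s$ *contains* a copy of every tent map inverse limit.

### New results

For $n\ge2$ let $[0,z_n]$ be the largest interval of this form on which $T^n$ is monotone, and put
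$$D_n=D_n(s)=T^n([0,z_n])\subset I.$$
These are the levels of the Hofbauer tower. One endpoint of $D_n$ is $c_n$.

Let $\mathcal U$ be the set of $s\in(\sqrt2,2]$ for which the intervals $D_n$ are dense, in the Hausdorff metric, among the subintervals of $I_s$.

**Theorem A.**

1. The set $\mathcal U$ is residual and has full Lebesgue measure in $(\sqrt2,2]$.
2. If $s\in\mathcal U$ and $t\in(\sqrt2,2]$, then $X_t\cong X_s$ if and only if $t\in\mathcal U$.

*In particular, the Core Ingram Conjecture is false.*

By conjugating shift maps, we see that for $s\in\mathcal U$ the space $X_s$ has a self-homeomorphism of entropy $\log t$ for every $t\in\mathcal U$. On the unrestricted inverse limit only integer multiples of $\log s$ occur [BŠ2].

Call $s$ **tame** if there is a constant $C$ such that for every $n\ge2$ some $j\ge0$ satisfies
$$T^j(D_n)=I\qquad\text{and}\qquad s^j|D_n|\le C.$$

**Theorem B.** If $s$ is tame, $t\in(\sqrt2,2]$ is arbitrary, and $X_t\cong X_s$, then $t=s$. All Fibonacci-like slopes are tame. So are all long-branched slopes, that is, those with $\inf_n|D_n|>0$.

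The long-branched maps include all maps with non-recurrent critical point, and also some with an infinite recurrent critical orbit (see [AABČ, §2.1]). So Theorem B extends the classification theorems of both [BŠ1] and [ABČ]. Slopes that are neither tame nor in $\mathcal U$ form a meagre null set, and we do not classify them among themselves.

Theorem A is proved in §§2–5, using only the standard facts below. Theorem B is proved in §6 and also uses results from the literature that are stated there.

### Standard facts

Unless described as open, intervals are compact and nondegenerate. A *lap* of a map is a maximal interval of strict monotonicity. A lap is *full* if it is mapped onto the whole image of the map. It is *interior* if both of its endpoints are turning points.

**(F1)** $T$ is exact: every subinterval of $I$ is mapped onto $I$ by some iterate. In particular $z_n\to0$.

**(F2)** The image of an interior lap of $T^n$ is some $D_k$. Indeed, the endpoints of the lap first hit $0$ at times $i<j<n$, and $T^i$ maps the lap onto $[0,z_{n-i}]$ or $[-z_{n-i},0]$.

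**(F3)** Suppose $0$ is not periodic. The *cutting times* $1=S_0<S_1<\cdots$ are $1$ and those $n\ge2$ with $0\in D_n$. The following hold (see [BŠ1, §2.1]).

- If $n$ is a cutting time, then $D_{n+1}=[c_{n+1},1]$. Otherwise $T$ maps $D_n$ affinely onto $D_{n+1}$.
- The endpoints of $D_n$ are $c_n$ and $c_{n-S}$, where $S$ is the largest cutting time below $n$.
- $S_k-S_{k-1}=S_{Q(k)}$ for a function $Q$, called the *kneading map*.

As in [BŠ1], $T$ is *Fibonacci-like* if $Q$ is eventually non-decreasing and $Q(k+1)>Q(Q(k)+1)$ for all large $k$.

## 2. Compositions of folds

A *fold* is a continuous, piecewise strictly monotone surjection between intervals with at most two laps. Homeomorphisms count as folds. Let $\mathcal K$ be the class of finite compositions of folds. It contains every $T^n\colon I\to I$.

**Lemma 1.** Let $F\in\mathcal K$.

(a) The restriction of $F$ to a subinterval, viewed as a map onto its image, is in $\mathcal K$.

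(b) $F$ has a full lap.

(c) If $x<y$ are consecutive points of a fibre of $F$, there is a continuous decreasing involution $\tau$ of $[x,y]$ with $F\tau=F$.

*Proof.* Part (a) holds for folds, and hence for their compositions. Every fold has a full lap, and composing the corresponding inverse branches gives (b).

For (c), write $F=u_k\cdots u_1$ with folds $u_i$. Let $i$ be least such that $G=u_i\cdots u_1$ is not injective on $[x,y]$. Then $G$ has exactly two laps on $[x,y]$. If $G(x)\ne G(y)$, one of these two values is taken again in $(x,y)$. Then $F$ takes the value $F(x)=F(y)$ in $(x,y)$, a contradiction. So $G(x)=G(y)$, and we let $\tau$ exchange the points that have the same image under $G$. ∎

The next lemma is the key to Theorem A. It says that everything outside two full laps can be folded away.

**Lemma 2.** Let $F\in\mathcal K$ have domain $[a,b]$, and let $H\subset[a,b]$ be an interval that begins and ends with a full lap of $F$. Then there is a surjection $r\colon[a,b]\to H$ in $\mathcal K$ with $F=F\circ r$.

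*Proof.* We use induction on the number of laps of $F$. If $H=[a,b]$, take the identity. Otherwise, by symmetry, assume that $H$ ends with the full lap $[q',q]$ and that $q<b$.

Let $x<b$ be the last point with $F(x)=F(b)$. It exists, and $x\ge q'$, because $[q',q]$ is full. Let $\tau$ be the involution of $[x,b]$ given by Lemma 1(c), and let $m$ be its fixed point. Then $m$ is a turning point of $F$ and $m>q'$. Hence $m\ge q$.

Define $u\colon[a,b]\to[a,m]$ to be the identity on $[a,m]$ and $\tau$ on $[m,b]$. This is a fold, and $F=Fu$. The map $F|_{[a,m]}\in\mathcal K$ has the same image as $F$, has fewer laps, and its domain contains $H$. Apply the induction hypothesis to it and precompose with $u$. ∎

## 3. Construction of the homeomorphisms

Call a path $G\colon J\to I_s$ *approximable* if it is a uniform limit of paths $T^n\phi$, where $n\ge0$ and $\phi\colon J\to I_s$ is an embedding. A *zigzag over* an interval $J$ is a map $w\colon[0,3]\to J$ that sends each of $[0,1]$, $[1,2]$, $[2,3]$ affinely onto $J$. It is a composition of two folds.

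**Proposition 3.** The following are equivalent.

(a) $s\in\mathcal U$.

(b) For some $\delta>0$, the set $\{c_n:|D_n|\ge\delta\}$ is dense in some interval.

(c) Every map in $\mathcal K$ with image in $I_s$ is approximable.

(d) Every zigzag over a subinterval of $I_s$ is approximable.

*Proof.* (a)⇒(b). Take $\delta=|I|/2$, and let $\Lambda$ be the closure of the set in (b). If $x,y\in I$ and $y-x>\delta$, then (a) gives $x\in\Lambda$ or $y\in\Lambda$. So $\Lambda$ contains the first or the last fifth of $I$.

(b)⇒(c). Split the set in (b) according to whether $c_n$ is the right or the left endpoint of $D_n$. One of the two parts is dense in an open interval $U\subset I$ with $|U|<\delta$. Suppose it is the part consisting of right endpoints. In the other case, exchange maxima and minima below.

For the corresponding $n$ we have $T^n(x)=c_n-s^n|x|$ on $[-z_n,z_n]$. After discarding finitely many $n$, this interval lies in $I$.

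Let $u$ be a fold with image in $U$ and with an interior maximum. By adding an arbitrarily small constant, we make its maximum equal to one of these $c_n$. Its image then lies in $D_n$, so the translated map equals $T^n\phi$ for an embedding $\phi$ into $[-z_n,z_n]$. Thus $u$ is approximable.

By (F1) and Lemma 1, some $T^j$ maps a subinterval of $U$ homeomorphically onto $I$. Both orientations occur, since we can follow this branch by the decreasing branch $T\colon[0,1]\to I$. Therefore every two-lap fold with image in $I$ has the form $T^ju$ with $u$ as above, and is approximable. Embeddings are trivially approximable.

Now use induction on the number of folds. Let $G=G_0u$, where $u$ is a fold and $G_0$ is approximable. First approximate $G_0$ by $T^n\phi$. Then approximate the fold $\phi u$ by $T^k\phi'$, with an error much smaller than $s^{-n}$. The path $T^{n+k}\phi'$ approximates $G$.

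(c)⇒(d) is immediate.

(d)⇒(a). Let $T^n\phi$ be close to a zigzag over $J$. The restriction of $T^n$ to $\phi([\frac12,\frac52])$ has image close to $J$, and its values at the two endpoints are close to the midpoint of $J$. A full lap of this restriction is therefore an interior lap of $T^n$. By (F2), some $D_k$ is close to $J$. ∎

**Lemma 4 (absorption).** Let $s\in\mathcal U$, let $g\colon J\to I_s$ be a surjection in $\mathcal K$, and let $\varepsilon>0$. Then there are $n\ge1$ and a surjection $f\colon I_s\to J$ in $\mathcal K$ with $\|gf-T_s^n\|_\infty\le5\varepsilon$.

*Proof.* We may assume $\varepsilon<|I|/4$. Let $w$ be a zigzag over $J$. By Proposition 3 there are $n$ and an embedding $\phi\colon[0,3]\to I$ with $\|T^n\phi-gw\|<\varepsilon$.

Let $I^-=[c_2+\varepsilon,c_1-\varepsilon]$. Let $v\colon I\to I^-$ fix $I^-$ and reflect the two end pieces of $I$ inwards. Then $v\in\mathcal K$ and $\|v-\mathrm{id}\|\le2\varepsilon$. Put $F=vT^n\in\mathcal K$.

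Both $T^n\phi([0,1])$ and $T^n\phi([2,3])$ contain $I^-$. In particular $n\ge1$. By Lemma 1, each of $\phi([0,1])$ and $\phi([2,3])$ contains an interval that $T^n$ maps homeomorphically onto $I^-$. These two intervals are full laps of $F$. Their convex hull $H$ satisfies
$$\phi([1,2])\subset H\subset\phi([0,3]).$$

Lemma 2 gives a surjection $r\colon I\to H$ in $\mathcal K$ with $Fr=F$. Put $f=w\phi^{-1}r$. This map is in $\mathcal K$, and it is onto $J$ because $H\supset\phi([1,2])$. Finally,
$$\|gf-T^n\|\le\|gw\phi^{-1}r-T^nr\|+\|T^nr-Fr\|+\|F-T^n\|\le\varepsilon+2\varepsilon+2\varepsilon.\qquad∎$$

We now run a back-and-forth argument with almost commuting diagrams. The method goes back to Mioduszewski [M], and Lemma 4 plays the role of the extension property in projective Fraïssé theory [IS].

**Proposition 5.** If $s,t\in\mathcal U$, then $X_s\cong X_t$.

*Proof.* Let $J_k$ be a copy of $I_s$ for even $k$ and a copy of $I_t$ for odd $k$. We construct surjections $f_k\colon J_{k+1}\to J_k$ in $\mathcal K$, and maps $P_k\colon J_{k+2}\to J_k$ that are positive iterates of $T_s$ for even $k$ and of $T_t$ for odd $k$.

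Let $f_0$ be a homeomorphism. Suppose $f_0,\dots,f_k$ and $P_0,\dots,P_{k-1}$ have been chosen. There are finitely many compositions $R\colon J_k\to J_i$, $i\le k$, of these maps, counting the identity, and each is uniformly continuous. So Lemma 4 with $g=f_k$ gives $f_{k+1}$ and $P_k$ such that
$$\|Rf_kf_{k+1}-RP_k\|\le2^{-k}\quad\text{for all such }R.\tag{1}$$

Identify $X_s$ with the space of sequences $(x_k)_{k\text{ even}}$ satisfying $x_k=P_kx_{k+2}$. Identify $X_t$ with the analogous space for odd indices. For $j\le k$ of equal parity, put $P_{j,k}=P_jP_{j+2}\cdots P_{k-2}$, with $P_{j,j}=\mathrm{id}$. For $x\in X_s$ and odd $j$, define
$$h(x)_j=\lim_{k\to\infty,\ k\text{ odd}}P_{j,k}f_k(x_{k+1}).$$

Two consecutive terms of this sequence are $P_{j,k}f_kP_{k+1}(x_{k+3})$ and $P_{j,k}P_kf_{k+2}(x_{k+3})$. By (1) they lie within $2^{-k-1}$ and $2^{-k}$, respectively, of $P_{j,k}f_kf_{k+1}f_{k+2}(x_{k+3})$. So the limit is uniform. Clearly $P_jh(x)_{j+2}=h(x)_j$, so $h\colon X_s\to X_t$ is a continuous map.

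The same estimates hold after applying any composition $R$ with domain $J_j$. Summing them gives
$$|R(h(x)_j)-Rf_j(x_{j+1})|\le2^{1-j}.\tag{2}$$

Define $h'\colon X_t\to X_s$ in the same way, with the parities exchanged. For even $j\le k$, (2) shows that $P_{j,k}f_k(h(x)_{k+1})$ is within $2^{-k}$ of $P_{j,k}f_kf_{k+1}(x_{k+2})$. By (1), the latter point is within $2^{-k}$ of $P_{j,k}P_k(x_{k+2})=x_j$. Letting $k\to\infty$ gives $h'h=\mathrm{id}$. In the same way $hh'=\mathrm{id}$. ∎

## 4. Proof of Theorem A(1)

We verify condition (b) of Proposition 3. The comparison of phase and parameter is in the spirit of Brucks and Misiurewicz [BM]. In this section slopes lie in $(\sqrt2,2)$.

An *$n$-cylinder* is a nonempty set of slopes defined by prescribing nonzero signs for $c_1,\dots,c_{n-1}$. Put $e_1=1$ and $e_{k+1}=-e_k\operatorname{sgn}c_k$. On an $n$-cylinder, $e_1,\dots,e_n$ are constant and $c_n$ is a polynomial in $s$. By induction, $T^n(x)=c_n-e_ns^nx$ on $[0,z_n]$, and
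$$|D_n|=s^nz_n=\min\{s^{n-k}|c_k|:1\le k<n,\ e_kc_k>0\}.\tag{3}$$

**Step 1: parameter derivatives.** Put $u_n=e_n\,dc_n/ds$. Then $u_1=0$ and $u_{n+1}=su_n+e_nc_n$. Hence
$$u_2=1,\qquad u_3=2s-1,\qquad u_4=3s^2-2s-1.$$
If $s\ge3/2$, then $u_5\ge su_4-1>3$. If $s\le3/2$, then $e_4=1$ and $c_4=(s-1)^2(s+1)>0$, so $u_5\ge su_4\ge5\sqrt2-4>3$.

Since $|c_n|\le1$, we have $u_{n+1}-\frac1{s-1}\ge s\left(u_n-\frac1{s-1}\right)$ and $u_{n+1}\le su_n+1$. As $\frac1{s-1}<\frac52$, it follows that
$$s^n/64\le u_n\le3s^n\qquad(n\ge2).\tag{4}$$

By induction, every $n$-cylinder with $n\geq 2$ is an open interval on which $c_n$ is strictly monotone. By (4) its length is at most $128\cdot2^{-n/2}$. It also follows that only countably many slopes have a periodic critical point. We discard these.

**Step 2: the slopes with $|D_n|\to0$ form a meagre null set.** For such a slope, $D_{S_k}$ contains both $0$ and $c_{S_k-S_{k-1}}$. Hence $S_k-S_{k-1}\to\infty$. So for all large $n$ there are at most $n/100$ cutting times below $n$.

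By (F3), the cutting times below $n$ determine the signs of $c_1,\dots,c_{n-1}$. The slopes with at most $n/100$ such cutting times therefore lie in at most $\sum_{i\le n/100}\binom ni\le2^{n/4}$ of the $n$-cylinders. Let $A_n$ be the union of the closures of these cylinders. Its measure tends to $0$. The slopes in question lie in $\bigcup_N\bigcap_{n\ge N}A_n$, which is a countable union of closed null sets.

**Step 3: a second exceptional set.** Let $V$ be an open interval with rational endpoints and let $\delta>0$ be rational. Let $E(V,\delta)$ be the interior of
$$\{t:\ c_n(t)\in V\text{ and }|D_n(t)|\ge\delta/4\text{ for some }n\ge2\}.$$
Consider the points outside $E(V,\delta)$ at which $E(V,\delta)$ has positive upper density. They form a null set by Lebesgue's density theorem. They form a nowhere dense set because they lie in the boundary of an open set. Discard these points for all $V$ and $\delta$, together with the slopes of Step 2.

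**Step 4: every remaining slope $s$ is in $\mathcal U$.** Choose a rational $\delta>0$ such that $|D_n(s)|\ge\delta$ for infinitely many $n$. For large such $n$, put
$$\Omega_n=[s-\delta s^{-n}/6,\ s].$$

We claim that $\Omega_n$ lies in the $n$-cylinder of $s$. Suppose it lies in the $k$-cylinder of $s$, where $k<n$. By (4), every $t\in\Omega_n$ satisfies
$$0\le e_kc_k(s)-e_kc_k(t)\le\tfrac12\delta s^{k-n}.$$
If $e_kc_k(s)<0$, then $e_kc_k(t)<0$. If $e_kc_k(s)>0$, then $e_kc_k(s)\ge\delta s^{k-n}$ by (3), so $e_kc_k(t)\ge\frac12\delta s^{k-n}$. The claim follows by induction on $k$.

For large $n$ we have $(t/s)^n\ge\frac12$ on $\Omega_n$. The preceding inequalities and (3) then give
$$|D_n(t)|\ge\delta/4\qquad(t\in\Omega_n).$$
By (4), the interval $c_n(\Omega_n)$ has length at least $\delta/768$. Along a subsequence, all these intervals contain a fixed open interval $U$.

Let $V\subset U$ have rational endpoints. By (4), the interval $\{t\in\Omega_n:c_n(t)\in V\}$ has length at least $(2|V|/\delta)|\Omega_n|$. Its interior lies in $E(V,\delta)$. So $E(V,\delta)$ has positive upper density at $s$, and Step 3 gives $s\in E(V,\delta)$.

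Thus $\{c_n(s):|D_n(s)|\ge\delta/4\}$ is dense in $U$, and $s\in\mathcal U$ by Proposition 3. ∎

Together with Proposition 5, this disproves the conjecture.

## 5. Flat arcs and the proof of Theorem A(2)

An arc $\alpha\subset X_s$ is *flat* if some $\pi_k$ is injective on it. Its *length* $|\alpha|=s^k|\pi_k\alpha|$ does not depend on the choice of such a $k$. Length is additive. For every $k$ we have $s^k|\pi_k\alpha|\le|\alpha|$, and so $\operatorname{diam}\alpha\le2|\alpha|$. If $\xi$ parametrizes a flat arc, then each $\pi_k\xi$ has the form $T^n\phi$ with $\phi$ an embedding.

The following argument is essentially that of [BB, Proposition 1].

**Lemma 6.** If $\Gamma\colon\mathbb R\to X_s$ is continuous and injective, then every arc $\Gamma([a,b])$ is flat.

*Proof.* Let $A=\Gamma([a-1,b+1])$. It is the inverse limit of the intervals $\pi_kA$. Each map $T\colon\pi_{k+1}A\to\pi_kA$ is a fold, so it has a continuous right inverse. Composing these right inverses gives a subarc $A_k\subset A$ that $\pi_k$ maps homeomorphically onto $\pi_kA$.

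Every point of $A$ is within $2^{1-k}$ of $A_k$. For large $k$, the arc $A_k$ therefore contains points near both ends of $A$, and hence contains $\Gamma([a,b])$. ∎

Let $p=1/(1+s)$ be the fixed point of $T$ in $I$. The inverse branch $x\mapsto(1-x)/s$ maps $I$ into itself. So there is a continuous injection $\gamma_s\colon\mathbb R\to X_s$ determined by
$$\pi_k\gamma_s(u)=p+(-s)^{-k}u\quad\text{whenever the right side lies in }I.\tag{5}$$
We have $|\gamma_s([a,b])|=b-a$. By (5) and (F1), every $\pi_k$ maps the image of every half-line onto $I$. Thus every half-line has dense image in $X_s$. The map $\iota_k^s(x)=\gamma_s((-s)^k(x-p))$ embeds $I$ in $X_s$ and satisfies $\pi_k\iota^s_k=\mathrm{id}$.

*Proof of Theorem A(2).* One direction is Proposition 5. For the other, let $s\in\mathcal U$, let $h\colon X_t\to X_s$ be a homeomorphism, and let $w$ be a zigzag over a subinterval of $I_t$.

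By Lemma 6, $\pi_kh\iota_0^tw\in\mathcal K$ for every $k$. By Proposition 3, this path is approximated by paths $T_s^n\phi$. Put $\xi=\iota^s_{n+k}\phi$, so that $\pi_k\xi=T_s^n\phi$. Taking $k$ large and then the approximation close, we make the embedding $\xi$ arbitrarily close to $h\iota_0^tw$. Then $\pi_0h^{-1}\xi$ is arbitrarily close to $w$.

By Lemma 6 applied to $h^{-1}\gamma_s$, the map $h^{-1}\xi$ parametrizes a flat arc. So $\pi_0h^{-1}\xi=T_t^N\phi'$ for some $N$ and some embedding $\phi'$. Hence $t$ satisfies Proposition 3(d), and $t\in\mathcal U$. ∎

## 6. Proof of Theorem B

### 6.1. Tame slopes

Long-branched slopes are tame, because by (F1) all intervals of length at least $\delta$ cover $I$ within a bounded time. This includes every slope with a finite critical orbit.

Let $T$ be Fibonacci-like with infinite critical orbit. Put $d_k=|c_{S_k}|$ and $\zeta_k=s^{-S_k}d_k$. By (F3) we have $\zeta_k=z_{S_k+1}$, so $\zeta_k$ is non-increasing. Also by (F3),
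$$|D_{S_k}|=d_k+d_{Q(k)}=s^{S_{Q(k)}}d_{k-1}.$$
By [BŠ1, Lemma 2.2], $d_k<d_{Q(k)}$ for all large $k$. Hence, for large $k$,
$$d_k\le2\zeta_{Q(k+1)}\le2\zeta_{Q(k)}\le2d_{k-1}.$$
Put $\theta_q=\min\{\frac12,2s^{-S_q}\}$. We conclude that there is $k_0$ with $d_k/|D_{S_k}|\le\theta_{Q(k)}$ for all $k\ge k_0$.

Now iterate an interval $D_n$. It is mapped affinely until it becomes some $D_{S_k}$. If $k\ge k_0$, its next image is $D_{S_{Q(k)}+1}$, and this step multiplies its length by at least $s(1-\theta_{Q(k)})$. Continue until the first time $j$ at which the image is $I$ or is some $D_{S_k}$ with $k<k_0$.

By (F1), no image repeats up to time $j$. So the values $Q(k)$ encountered are distinct, and
$$2\ge|T^jD_n|\ge s^j|D_n|\prod_{q\ge0}(1-\theta_q).$$
The product is positive. A bounded number of further iterates gives $I$. Thus $s$ is tame.

### 6.2. Reduction to infinite critical orbits

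A *folding point* of $X_s$ is a point with no neighbourhood homeomorphic to the product of a Cantor set and an open arc. By [R, Theorem 2.2], the folding points are exactly the points all of whose coordinates lie in the limit set $\omega(0)$.

So there are finitely many folding points if and only if $\omega(0)$ is finite. Since all periodic orbits are repelling, this happens if and only if the critical orbit is finite. If $X_s\cong X_t$ and one critical orbit is finite, then both are finite, and $s=t$ by Štimac's theorem [Š] quoted in §1.

**From now on both critical orbits are infinite.**

### 6.3. Depths and palindromes

A point $x$ has *depth* $j$ if $T^j(x)=0$. Such a $j$ is unique. Let $a_j$ be the number of points of depth $j$ in $I$. They all lie in the interior of $I$.

**Lemma 7.** There is $L$ such that $T^n|_I$ has at most $Ls^n$ laps for all $n$. Moreover, every open subinterval of $I$ contains $s^{j+o(j)}$ points of depth $j$.

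*Proof.* Choose $K$ with $2\sum_{k>K}s^{-k}\le\frac12$. Choose $\eta>0$ such that $(-\eta,\eta)\subset I$ contains none of $c_1,\dots,c_K$.

Exactly $a_n$ laps of $T^n$ cover $0$. At most $2+2\sum_{K<k\le n}a_{n-k}$ laps have an endpoint mapped into $(-\eta,\eta)$. Every other lap that covers $0$ covers $(-\eta,\eta)$. The total variation of $T^n$ is $s^n|I|\le2s^n$, so
$$a_n\le s^n/\eta+2+2\sum_{K<k\le n}a_{n-k}.$$
By induction $a_n\le(2/\eta+4)s^n$. The number of laps is $1+\sum_{j<n}a_j$, which gives the first claim.

The number of laps is also at least $s^n$, and $a_j$ is non-decreasing because $T$ is onto. Hence $a_n\ge(s^n-1)/n$. By (F1), a given open interval contains between $a_{j-j_0}$ and $a_j$ points of depth $j$, for some fixed $j_0$ and all $j\ge j_0$. ∎

The interior of an interval $H\subset I$ contains a unique point of least depth $j$, and $T^j$ is affine on $H$. Call $H$ a *palindrome* if this point is the midpoint of $H$. In that case the reflection $\rho$ of $H$ satisfies $T^{j+1}\rho=T^{j+1}$, and it preserves the depths of interior points.

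Say that $T^n$ is *$\varepsilon$-symmetric on $H$ about $m$* if there is a continuous decreasing involution $\tau$ of $H$ with $\tau(m)=m$ and $|T^n\tau-T^n|<\varepsilon$ on $H$. We use the following result, which is [BBS, Proposition 3.6] in the form stated in [ABČ, §3.2].

> **Symmetry theorem.** Suppose the critical orbit is infinite. For every $\delta>0$ there is $\varepsilon>0$ with the following property. If $H=[a,b]\subset I$, $a<-\delta$, $b>\delta$ and $|m|>\delta$, then no iterate $T^n$ is $\varepsilon$-symmetric on $H$ about $m$.

**Lemma 8.** Suppose $T^{n_i}$ is $\varepsilon_i$-symmetric on $H_i\subset I$ about $m_i$, where $n_i\to\infty$, $\varepsilon_i\to0$, $m_i\to m$, and $H_i$ converges to a nondegenerate interval $H$. Then $H$ is a palindrome with midpoint $m$.

*Proof.* Let $\tau_i$ be the involutions, and let $J\subset H_i$ be an interval. Comparing variations lap by lap gives
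$$s^{n_i}|\tau_iJ|\ge s^{n_i}|J|-2\varepsilon_iLs^{n_i}.$$
Exchanging $J$ and $\tau_iJ$, we get $\big||\tau_iJ|-|J|\big|\le2L\varepsilon_i$. In particular $m$ is the midpoint of $H$.

Let $y$ be the point of least depth $j$ in the interior of $H$. By the same estimate, we can shrink the $H_i$ to $\tau_i$-invariant intervals $H_i'$ that converge to an interval concentric with $H$, slightly smaller than $H$, and with $y$ in its interior.

For large $i$ the map $T^j$ is affine on $H_i'$. So $T^{n_i-j}$ is $\varepsilon_i$-symmetric on $T^jH_i'$ about $T^jm_i$. These intervals contain a fixed neighbourhood of $0$. The symmetry theorem forces $T^jm=0$, so $m=y$. ∎

### 6.4. Rescaling a homeomorphism

Let $s$ be tame and let $h\colon X_t\to X_s$ be a homeomorphism. We rescale $h$ along long arcs and pass to a limit. A similar idea is used for tiling spaces in [Kw].

**Lemma 9.** For every $\eta>0$ there is $\kappa>0$ such that, whenever $\alpha\subset X_t$ and $\beta=h(\alpha)$ are flat arcs and $k\ge0$,
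$$|\pi_k\beta|\ge\eta\ \Rightarrow\ |\alpha|\ge\kappa s^k,\qquad\qquad|\pi_k\alpha|\ge\eta\ \Rightarrow\ |\beta|\ge\kappa t^k.$$

*Proof.* Suppose $|\pi_k\beta|\ge\eta$. By Lemma 1, $\pi_k$ maps a subarc of $\beta$ homeomorphically onto $J=\pi_k\beta$. The map $T_s^k|_J$ has variation at least $\eta s^k$. It has at most $Ls^k$ laps, each with an image of length at most $2$. So at least $\eta s^k/4$ of these laps have an image of length at least $\eta/(2L)$.

These laps give non-overlapping subarcs of $\beta$ of diameter at least $\eta/(2L)$. By uniform continuity of $h$, the diameters of their preimages are bounded below by a positive constant depending only on $\eta$ and $h$. So are the lengths of these preimages. This proves the first implication. The argument did not use tameness, so the second follows by symmetry. ∎

**Proposition 10.** There is a homeomorphism $g$ from $I_s$ onto an interval $B\subset I_t$ such that $g$ and $g^{-1}$ send palindromes contained in the interiors of their domains to palindromes, taking midpoints to midpoints.

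*Proof.* Put $\Gamma=h\gamma_t$. By Lemma 6, on every compact interval $\pi_n\Gamma$ is an iterate of $T_s$ composed with an embedding. It is monotone on no half-line, because half-lines have dense images. So $0$ lies in a bounded lap $W_n$ of $\pi_n\Gamma$. By Lemma 6, $W_n$ eventually contains any given compact set.

Put $\alpha_n=\gamma_t(W_n)$ and $\beta_n=h(\alpha_n)$. Then $|\alpha_n|\to\infty$, and Lemma 9 gives $|\beta_n|\to\infty$. Below, $n$ is large.

*The scale of $\beta_n$.* By (F2), $\pi_n\beta_n=D_k(s)$ for some $k$. Take $j$ as in the definition of tameness and put $q=q_n=n-j$. Then
$$|\beta_n|=s^n|D_k|\le Cs^q.$$
So $q\to\infty$, and $\pi_q\beta_n=T_s^jD_k=I_s$. By Lemma 1 there is an embedding $\lambda_n\colon I_s\to\beta_n$ with $\pi_q\lambda_n=\mathrm{id}$.

*The scale of $\alpha_n$.* Let $m=m_n$ be least with $t^{-m}|\alpha_n|\le\frac12$. Then $m\to\infty$. The interval of radius $\frac12$ about the fixed point $1/(1+t)$ lies in $I_t$, and $0\in W_n$. So (5) shows that $\pi_m$ is injective on $\alpha_n$. By minimality of $m$, we have $|\pi_m\alpha_n|\ge\frac14$.

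*Comparing the scales.* Lemma 9 with $\eta=\frac14$ gives
$$\kappa s^q\le|\alpha_n|\le t^m,\qquad\kappa t^m\le|\beta_n|\le Cs^q.$$
Thus $s^q/t^m$ is bounded away from $0$ and $\infty$.

Consider the embeddings $g_n=\pi_mh^{-1}\lambda_n\colon I_s\to I_t$. For an interval $J\subset I_s$, the arc $\lambda_nJ$ has length $s^q|J|$, and the arc $h^{-1}\lambda_nJ$ has length $t^m|g_nJ|$. By Lemma 9, for every $\eta>0$ there is $\eta'>0$, independent of $n$, such that
$$|g_nJ|\ge\eta\Rightarrow|J|\ge\eta',\qquad|J|\ge\eta\Rightarrow|g_nJ|\ge\eta'.$$
By the Arzelà–Ascoli theorem, a subsequence of $(g_n)$ converges uniformly to an embedding $g$. Put $B=g(I_s)$. Along this subsequence, $g_n^{-1}\to g^{-1}$ on compact subsets of the interior of $B$.

*Palindromes.* Let $H\subset I_s$ be a palindrome with reflection $\rho$ and with midpoint $y$ of depth $i$. For $x\in H$, the points $\lambda_n(x)$ and $\lambda_n(\rho x)$ agree in the coordinates $0,\dots,q-i-1$. So their distance tends to $0$, uniformly in $x$.

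We have $\pi_0h^{-1}\lambda_n=T_t^mg_n$, and $h^{-1}$ is uniformly continuous. Hence $T_t^m$ is $\varepsilon_n$-symmetric on $g_nH$ about $g_n(y)$, with involution $g_n\rho g_n^{-1}$ and with $\varepsilon_n\to0$. By Lemma 8, $g(H)$ is a palindrome with midpoint $g(y)$.

For a palindrome in the interior of $B$, apply the same argument to $\mu_n=h^{-1}\lambda_ng_n^{-1}$. This map satisfies $\pi_m\mu_n=\mathrm{id}$ and $\pi_0h\mu_n=T_s^qg_n^{-1}$. ∎

### 6.5. Recovering the slope

Every point that has a depth is the midpoint of arbitrarily small palindromes. So $g$ restricts to a bijection between the points that have a depth in the interiors of $I_s$ and of $B$.

We claim that $g$ sends points of equal depth to points of equal depth. It suffices to consider consecutive points $x<x'$ of depth $k$. Since $T_s^k$ is not injective on $[x,x']$, the point $y$ of least depth in $(x,x')$ has depth less than $k$. Reflecting the nearer of $x,x'$ in $y$ gives a point of depth $k$ in $[x,x']$. So $y$ is the midpoint of $[x,x']$.

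Thus $[x,x']$ is a palindrome, and so is a slightly larger concentric interval $H$. By Proposition 10, $g([x,x'])$ and $g(H)$ are both palindromes with midpoint $g(y)$. So $g(x)$ and $g(x')$ are mirror images in the interior of the palindrome $g(H)$, and they have equal depth. This proves the claim. The same argument applies to $g^{-1}$.

Let $b_j$ be the number of points of depth $j$ for $T_t$ in the interior of $B$. We have obtained a bijection
$$\psi\colon\{j:a_j>0\}\to\{j:b_j>0\}\qquad\text{with}\qquad b_{\psi(j)}=a_j.$$
Therefore, for every $R$,
$$\#\{j:0<a_j\le R\}=\#\{j:0<b_j\le R\}.$$
By Lemma 7, as $R\to\infty$ the left side is asymptotic to $\log R/\log s$ and the right side to $\log R/\log t$. Hence $s=t$. ∎

## References

[AABČ] L. Alvin, A. Anušić, H. Bruin, J. Činč, *Folding points of unimodal inverse limit spaces*, Nonlinearity 33 (2020); arXiv:1902.00188.

[ABČ] A. Anušić, H. Bruin, J. Činč, *The Core Ingram Conjecture for non-recurrent critical points*, Fund. Math. 241 (2018); arXiv:1512.07073.

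[BB] K. Brucks, H. Bruin, *Subcontinua of inverse limit spaces of unimodal maps*, Fund. Math. 160 (1999), 219–246.

[BBD] M. Barge, K. Brucks, B. Diamond, *Self-similarity in inverse limit spaces of the tent family*, Proc. Amer. Math. Soc. 124 (1996), 3563–3570.

[BBS] M. Barge, H. Bruin, S. Štimac, *The Ingram conjecture*, Geom. Topol. 16 (2012), 2481–2516.

[BM] K. Brucks, M. Misiurewicz, *The trajectory of the turning point is dense for almost all tent maps*, Ergodic Theory Dynam. Systems 16 (1996), 1173–1183.

[BŠ1] H. Bruin, S. Štimac, *Fibonacci-like unimodal inverse limit spaces and the core Ingram conjecture*, Topol. Methods Nonlinear Anal. 47 (2016), 147–185; arXiv:1305.4621.

[BŠ2] H. Bruin, S. Štimac, *Entropy of homeomorphisms on unimodal inverse limit spaces*, Nonlinearity 26 (2013), 991–1000.

[IS] T. Irwin, S. Solecki, *Projective Fraïssé limits and the pseudo-arc*, Trans. Amer. Math. Soc. 358 (2006), 3077–3096.

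[K] L. Kailhofer, *A classification of inverse limit spaces of tent maps with periodic critical points*, Fund. Math. 177 (2003), 95–120.

[Kw] J. Kwapisz, *Rigidity and mapping class group for abstract tiling spaces*, Ergodic Theory Dynam. Systems 31 (2011).

[M] J. Mioduszewski, *Mappings of inverse limits*, Colloq. Math. 10 (1963), 39–44.

[R] B. Raines, *Inhomogeneities in non-hyperbolic one-dimensional invariant sets*, Fund. Math. 182 (2004), 241–268.

[Š] S. Štimac, *A classification of inverse limit spaces of tent maps with finite critical orbit*, Topology Appl. 154 (2007), 2265–2281.
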